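\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Standing Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Hm}{\mathcal{H}}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title[Lipschitz Constants in Every Dimension]{The Infimum of Lipschitz Constants of a Dynamical System in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

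\begin{abstract}
How far can a change of metric lower the Lipschitz constant of a map without inflating the dimension of the space? We answer this in terms of a sequence of conjugacy invariants $h_0\geq h_1\geq\cdots$, where $h_0$ is the topological entropy and $h_j$ is the entropy that slices of codimension $j$ cannot avoid. For every continuous map of a compact metrizable space with no continua of periodic points, the least Hausdorff dimension of a metric making it $\lambda$-Lipschitz is attained and equals $\sup_j(j+h_j/\log\lambda)$. For $C^\infty$ maps, with no condition on periodic points, we also construct metrics of finite volume. Among metrics of finite volume, the infimum of Lipschitz constants is the exponential of the entropy for every $C^\infty$ surface diffeomorphism, it is $\sqrt q$ for every rational map or endomorphism of $\CP^k$ of degree $q$, and it is $1$ for a $C^\infty$ map exactly when the entropy vanishes.
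\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A map with Lipschitz constant $\lambda>1$ on a compact metric space of Hausdorff dimension $D$ has topological entropy $h(f)\leq D\log\lambda$ \cite{DZG,Mi}. For several special classes of maps one knows how to choose a metric which makes this estimate sharp, or nearly so:
\begin{itemize}
\item $D=1$ and $\lambda=\exp h(f)$,\\ \strut\hfill -- Parry \cite{P}, for transitive piecewise monotone interval maps;
\item $D=1$ and $\lambda$ close to $\exp h(f)$,\\ \strut\hfill -- Bobok and Roth \cite{BR}, for piecewise monotone or $C^\infty$ interval maps;
\item $D\log\lambda$ close to $h(f)$, with $D$ not prescribed,\\ \strut\hfill -- Roth and Roth \cite{RR}, for linear toral maps and positively expansive maps.
\end{itemize}
In higher dimensions entropy is not the only obstruction. A rational map and a smooth surface diffeomorphism may both have entropy $\log 4$. We will see that in a two-dimensional metric the first can always be made $2$-Lipschitz, while the second is never better than $4$-Lipschitz.

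Let $f$ be a continuous self-map of a nonempty compact metrizable space $X$. By a \emph{metric} we always mean one inducing the topology of $X$, so to vary the metric is to move through the conjugacy class of $f$. Write $\HD_\rho$ and $\Hm^s_\rho$ for Hausdorff dimension and measure. We study
\[
D_f(\lambda)=\inf\{\HD_\rho(X): f\text{ is $\lambda$-Lipschitz for }\rho\},\qquad \lambda>1,
\]
and, when $X$ is a manifold of dimension $d$,
\[
\Lambda(f)=\inf\{\lambda>1: f\text{ is $\lambda$-Lipschitz for some $\rho$ with }\Hm^d_\rho(X)<\infty\}.
\]
On the interval, $\Lambda(f)$ is the invariant of \cite{BR}.\footnote{If $\Hm^1_\rho([0,1])<\infty$, then $x\mapsto\Hm^1_\rho([0,x])$ conjugates $f$ to a map which is $\lambda$-Lipschitz for the Euclidean metric. Constants below $1$ are ignored in both papers.}

Our main result determines $D_f$. We define conjugacy invariants $h_j(f)$, the \emph{slice entropies}, and prove that if $f$ has no nondegenerate continuum of periodic points, then
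\begin{equation}\label{main}
D_f(\lambda)=\sup_{j\geq0}\Big(j+\frac{h_j(f)}{\log\lambda}\Big),
\end{equation}
and an optimal metric exists (Theorem~\ref{th:main}). No smoothness, invertibility, expansiveness or Markov structure is assumed. For a homeomorphism or smooth map of a $d$-manifold, the best Lipschitz constant in dimension $d$ is therefore $\exp\max_k h_{d-k}(f)/k$ (Corollary~\ref{cor:manifold}). For $C^\infty$ and holomorphic maps we obtain metrics of finite volume as well (Theorems~\ref{th:smooth} and~\ref{th:kahler}). This gives the exact value of $\Lambda(f)$ for smooth surface diffeomorphisms, endomorphisms of projective space and automorphisms of K\"ahler surfaces (Corollary~\ref{cor:values}).

Formula \eqref{main} is a dynamical counterpart of Szpilrajn's theorem that topological dimension is the least Hausdorff dimension of a metric \cite{Sz}. Our proofs borrow several known ideas. Putting boundaries in general position along orbits goes back to Kulesza \cite{K} and Lindenstrauss \cite{L}. Good metrics are found by Baire category in \cite{Sz} and, for mean dimension, in \cite{L}; see also \cite{LT}. The slice entropies are analogues of Balka's inductive topological Hausdorff dimensions \cite{Ba}. Section~\ref{sec:smooth} combines the weighted series of \cite{BR} with the estimates of Yomdin and Gromov \cite{Y,G1,G2}.

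Two questions are left open. We do not know whether \eqref{main} needs the hypothesis on periodic points. Also, our metrics come from embeddings in Hilbert space, and for $d\geq2$ we do not show that the same constants can be approached by topological conjugates acting on a Riemannian manifold.

\section{First observations}\label{sec:prelim}

We need Bowen's entropy of a subset \cite{Bo}. Fix any metric $\dist$ on $X$. The \emph{Bowen ball} $B_n(y,r)$, of length $n$ and radius $r$, is the open set of all $x$ with $\dist(f^ix,f^iy)<r$ for $0\leq i<n$. The \emph{$c$-weight} of a countable family of Bowen balls of lengths $n_1,n_2,\ldots$ is $\sum_a e^{-cn_a}$. For $Y\neq\emptyset$, let $h(Y)$ be the infimum of all $c>0$ such that, for every $r>0$, $Y$ has covers of arbitrarily small $c$-weight by Bowen balls of radius $r$. Put $h(\emptyset)=-\infty$.

This quantity does not depend on $\dist$ and does not increase under factor maps. It satisfies $h(\bigcup_nY_n)=\sup_nh(Y_n)$ and $h(X)=h(f)$. If $f$ is a homeomorphism, $\mu$ is an ergodic invariant probability measure and $\mu(Y)>0$, then $h(Y)\geq h_\mu(f)$. (This is \cite[Theorem 1]{Bo}, applied to the union of all iterates of $Y$.)

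A \emph{cut} between disjoint closed sets $A,A'$ is a closed set whose complement is the union of two disjoint open sets $U\supset A$ and $U'\supset A'$. We will use the \emph{cube lemma}: any $j$ cuts, one between each pair of opposite faces of $[0,1]^j$, have a common point \cite[Chapter IV]{HW}.

\begin{definition}
The \emph{slice entropies} of $f$ are $h_0(f)=h(f)$ and
\[
h_j(f)=\sup\ \inf\ h\big(f^{-n_1}B_1\cap\cdots\cap f^{-n_j}B_j\big),\qquad j\geq1.
\]
The supremum is over all choices of $j$ pairs $(A_i,A_i')$ of disjoint closed sets and $j$ times $n_i\geq0$. The infimum is over all cuts $B_i$ between $A_i$ and $A_i'$. We call these intersections \emph{slices}.
\end{definition}

The $h_j$ are conjugacy invariants with values in $\{-\infty\}\cup[0,\infty]$, and $h_{j+1}\leq h_j$. For a homeomorphism it is enough to take all $n_i=0$. On a $d$-manifold the cube lemma gives $h_d\geq0$.

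Each slice entropy restricts the Lipschitz constant. The case $j=0$ below is the inequality of \cite{DZG,Mi}.

\begin{proposition}\label{prop:lower}
If $f$ is $\lambda$-Lipschitz for $\rho$ and $\lambda>1$, then
\[
\HD_\rho(X)\geq j+\frac{h_j(f)}{\log\lambda}\qquad\text{for all }j\geq0.
\]
\end{proposition}

\begin{proof}
We may assume $D=\HD_\rho(X)<\infty$. A set of diameter at most $\delta$, where $0<\delta<r$, lies in a Bowen ball of radius $r$ whose length $n$ satisfies $\lambda^{-n}\leq\delta/r$. Hence
\begin{equation}\label{dzg}
\Hm^s_\rho(Y)=0\ \Longrightarrow\ h(Y)\leq s\log\lambda\qquad(s>0).
\end{equation}
This settles $j=0$. For $j\geq1$, fix pairs $(A_i,A_i')$ and times $n_i$. If one of the sets is empty, then there is an empty cut. Otherwise consider the Lipschitz map
\[
F:X\to\R^j,\qquad F(x)=\big(\rho(f^{n_i}x,A_i)\big)_{i=1}^j.
\]
Its fibers over the box $\prod_i(0,\rho(A_i,A_i'))$ are slices. If $j>D$, then $F(X)$ has Lebesgue measure zero, so one of these slices is empty. If $j\leq D<s$, then Eilenberg's inequality $\int^*\Hm_\rho^{s-j}(F^{-1}y)\,dy\leq C\,\Hm_\rho^s(X)$ \cite[2.10.25]{F} shows that almost every fiber is $\Hm_\rho^{s-j}$-null. By \eqref{dzg}, $h_j\leq(s-j)\log\lambda$. Let $s$ decrease to $D$.
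\end{proof}

Slices are forced to carry entropy when they have to cross stable manifolds.

\begin{proposition}\label{prop:pesin}
Let $f$ be a $C^2$ diffeomorphism of a closed manifold. If an ergodic measure $\mu$ has at least $j$ negative Lyapunov exponents, then $h_j(f)\geq h_\mu(f)$. In particular $h_1(f)=h(f)$, and if $f$ is holomorphic, then $h_2(f)=h(f)$.
\end{proposition}

\begin{proof}
Pesin's stable manifold theorem \cite{BP} provides a compact set $K$ with $\mu(K)>0$ and embeddings $\gamma_x$ of $[0,1]^j$, depending continuously on $x\in K$, whose images consist of points forward asymptotic to $x$. Let $A_i$ and $A_i'$ be the unions over $x\in K$ of the $\gamma_x$-images of the faces $t_i=0$ and $t_i=1$. After replacing $K$ by a compact subset of positive measure and small diameter, these two compact sets are disjoint. Let $Y$ be any slice for these pairs, with all $n_i=0$. By the cube lemma $Y$ meets the image of every $\gamma_x$, so each point of $K$ is asymptotic to a point of $Y$.

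Fix $r>0$ and $c>h(Y)$. Then $K=\bigcup_NK_N$, where $K_N$ consists of those $x\in K$ for which some $y\in Y$ has $\dist(f^ix,f^iy)<r$ for all $i\geq N$. Split $X$ into finitely many sets, say $C_N$, on which the first $N$ iterates vary by less than $r$. The points of $K_N$ whose partner $y$ lies in a given ball $B_n(z,r)$ are then covered by $C_N$ Bowen balls of length $n$ and radius $4r$. Thus every $K_N$, and therefore $K$, has covers of radius $4r$ and arbitrarily small $c$-weight. Hence $h(Y)\geq h(K)\geq h_\mu(f)$.

By Ruelle's inequality for $f^{-1}$, an ergodic measure of positive entropy has a negative exponent. In the holomorphic case every exponent has even real multiplicity. The last sentence now follows from the variational principle.
\end{proof}

\begin{example}\label{ex:torus}
Let $f(x)=(a_1x_1,\ldots,a_dx_d)$ on the $d$-torus, with integers $a_1>\cdots>a_d\geq2$. Then $h_j=\log(a_1\cdots a_{d-j})$ for $j\leq d$.

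For the lower bound use the pairs $\{x_i=0\}$, $\{x_i=\frac12\}$ with $i>d-j$. By the cube lemma every slice projects onto the torus of the first $d-j$ coordinates. For the upper bound raise the metric of the $i$th circle to the power $\min\{1,\log\lambda/\log a_i\}$, as in \cite{RR}. This makes $f$ $\lambda$-Lipschitz in dimension $\sum_i\max\{1,\log a_i/\log\lambda\}$. Now apply Proposition~\ref{prop:lower} with $\lambda=a_{d-j}$, or with $\lambda=a_1$ if $j=d$. Here each of the terms $j=0,\ldots,d$ in \eqref{main} is the largest for some range of $\lambda$.
\end{example}

All the metrics we construct have the same form. Given $\lambda>1$ and a continuous map $\Phi$ from $X$ to a Hilbert space, put
\begin{equation}\label{rho}
\rho_\Phi(x,y)=\Big(\sum_{i=0}^\infty\lambda^{-2i}\,|\Phi(f^ix)-\Phi(f^iy)|^2\Big)^{1/2}.
\end{equation}
This is a continuous pseudometric with $\rho_\Phi(fx,fy)\leq\lambda\rho_\Phi(x,y)$. If $\Phi$ is injective, then it is a metric. The whole problem is to control its size.

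\section{When volume growth bounds the Lipschitz constant}\label{sec:smooth}

In this section $M$ is a closed connected smooth manifold of dimension $d\geq1$. Nothing is assumed about periodic points.

\begin{theorem}\label{th:smooth}
If $f:M\to M$ is $C^\infty$, then $\Lambda(f)\leq\exp h(f)$.
\end{theorem}

\begin{theorem}\label{th:kahler}
Suppose $M$ is K\"ahler and $f:M\to M$ is holomorphic and surjective. Let $q$ be the spectral radius of $f^*$ on $H^{1,1}(M)$. Then $\Lambda(f)\leq\sqrt q$.
\end{theorem}

\begin{corollary}\label{cor:zero}
A $C^\infty$ map of $M$ has zero entropy if and only if $\Lambda(f)=1$.
\end{corollary}

\begin{corollary}\label{cor:values}\strut
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item For a $C^\infty$ diffeomorphism of a closed surface, $\Lambda(f)=\exp h(f)$.
\item For a holomorphic endomorphism of $\CP^k$ of algebraic degree $q\geq2$, $\Lambda(f)=\sqrt q$.
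\item For an automorphism of a compact K\"ahler surface, $\Lambda(f)=\exp(h(f)/2)$.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of the corollaries]
Proposition~\ref{prop:lower} gives $\log\Lambda(f)\geq h_j/(d-j)$ for $j<d$. Use $j=0$ for Corollary~\ref{cor:zero} and for (ii). Use $j=1$ for (i) and $j=2$ for (iii), together with Proposition~\ref{prop:pesin}. The theorems give the matching upper bounds, since by the Gromov--Yomdin theorem \cite{G2,Y} the entropy is $k\log q$ in (ii) and $\log q$ in (iii).
\end{proof}

Both theorems are proved by the same scheme. Embed $M$ smoothly in some $\R^m$ and let $\rho$ be the metric \eqref{rho} given by the inclusion. For $n\geq0$ put
\[
\delta=\lambda^{-n},\qquad\Psi_n(x)=(\lambda^{-i}f^ix)_{i=0}^n,\qquad\Gamma_n=\Psi_n(M).
\]
The letter $C$ denotes various constants independent of $n$. We have $\rho(x,y)\leq|\Psi_nx-\Psi_ny|+C\delta$. So $\Hm_\rho^d(M)<\infty$ will follow if every $\Gamma_n$ can be covered by $C\delta^{-d}$ balls of radius $C\delta$.

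For a large constant $C_0$, call $y\in\Gamma_n$ \emph{thick} if $\Hm^d(\Gamma_n\cap B(y,C_0\delta))\geq\delta^d/C_0$. A $2C_0\delta$-separated set of thick points has at most $C_0\delta^{-d}\Hm^d(\Gamma_n)$ elements. It therefore suffices to prove:
\begin{enumerate}[label=(\alph*)]
\item $\Hm^d(\Gamma_n)\leq C$;
\item the points of $\Gamma_n$ which are not thick lie in $C\delta^{-d}$ balls of radius $C\delta$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{th:kahler}]
This is a weighted form of Gromov's argument \cite{G2}. Let $\lambda>\sqrt q$, $d=2k$, and let $\omega$ be a K\"ahler form. The Riemannian metric pulled back by $\Psi_n$ is comparable, uniformly in $n$, with the metric of $\omega_n=\sum_{i\leq n}\lambda^{-2i}(f^i)^*\omega$. The cohomology classes of the $\omega_n$ converge, because $\lambda^2>q$. Thus $\int\omega_n^k$ is bounded, which proves (a).

We claim that every point $\Psi_n(x)$ is thick. There are $r,L>0$ such that every $z\in M$ has a holomorphic chart $\phi_z$, with $\phi_z(z)=0$, which is $L$-bi-Lipschitz on a neighborhood of $\{y\in M:|y-z|\leq r\}$. On the Bowen ball $W=B_{n+1}(x,r)$ define the holomorphic embedding
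\[
G(y)=\big(\lambda^{-i}\phi_{f^ix}(f^iy)\big)_{i=0}^n.
\]
Then $\Psi_n\circ G^{-1}$ is $L$-bi-Lipschitz, and $|G|\geq r\delta/L$ on $\partial W$. So $G(W)$ meets the open ball of radius $r\delta/L$ about the origin in a closed complex submanifold through the origin. By Lelong's inequality its volume is at least $(\pi^k/k!)(r\delta/L)^{2k}$, whatever the ambient dimension. This proves the claim, and with it (b).
\end{proof}

For real maps there may be points which are not thick. We count them with two tools. The first is the Yomdin--Gromov reparametrization of Bowen balls, applied to a minimal cover of $M$ by Bowen balls of a small fixed radius.

\begin{theorem}[\cite{Y,G1,Bu}]\label{th:yomdin}
Let $f:M\to M$ be $C^\infty$, $\nu>\exp h(f)$ and $p\geq1$. There is $C$ such that, for every $n$, $M$ is covered by the images of at most $C\nu^n$ maps $\sigma:[0,1]^d\to M$ of class $C^p$ for which all partial derivatives of $f^i\circ\sigma$ of orders $1,\ldots,p$ are bounded by $C$ for $0\leq i\leq n$.
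\end{theorem}

The second replaces Lelong's inequality. Its proof is in the appendix.

\begin{lemma}\label{lem:poly}
Given $d$, $p$ and $R$, there is $C$ with the following property. Let $Q\subset\R^d$ be a closed cube and $0<\delta\leq1$. Let $P,F:Q\to\ell^2$, where $P$ is a polynomial of degree less than $p$, $F$ is continuous, $|P|\leq R$ and $|F-P|\leq\delta/2$. Then, outside at most $C\delta^{1-d}$ balls of radius $C\delta$, every $y\in F(Q)$ satisfies
\[
\Hm^d\big(F(Q)\cap B(y,C\delta)\big)\geq\delta^d/C.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:smooth}]
Let $\lambda>\nu>\exp h(f)$, and choose $p$ with $\nu\lambda^{d/p}\leq\lambda$. Write $f^i_a$ for the $a$th coordinate of $f^i$. The Jacobian of $\Psi_n$ is at most the sum of the absolute values of its $d\times d$ minors, so
\[
\Hm^d(\Gamma_n)\leq\sum_{i_1,\ldots,i_d\geq0}\lambda^{-i_1-\cdots-i_d}\sum_{a_1,\ldots,a_d\leq m}\int_M\big|df^{i_1}_{a_1}\wedge\cdots\wedge df^{i_d}_{a_d}\big|.
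\]
Pull each integral back by the maps of Theorem~\ref{th:yomdin} for the time $\max_l i_l$. This bounds it by $C\nu^{\max_l i_l}\leq C\nu^{i_1+\cdots+i_d}$. The series converges, which proves (a).

Now use the maps $\sigma$ for the time $n$. Since $\sum\lambda^{-2i}<\infty$, the maps $F=\Psi_n\circ\sigma$ are bounded in $C^p$, uniformly in $n$ and $\sigma$. Divide $[0,1]^d$ into at most $C\delta^{-d/p}$ cubes $Q$, on each of which $F$ is within $\delta/2$ of a Taylor polynomial of degree less than $p$. The number of pairs $(\sigma,Q)$ is at most $C\nu^n\delta^{-d/p}\leq C\delta^{-1}$, and the sets $F(Q)$ cover $\Gamma_n$. By Lemma~\ref{lem:poly}, the points of one $F(Q)$ which are not thick lie in $C\delta^{1-d}$ balls of radius $C\delta$. This proves (b).
\end{proof}

\section{Continuous maps without continua of periodic points}\label{sec:cont}

We return to a continuous map $f$ of an arbitrary compact metrizable space $X$. There is now no preferred $\Phi$ in \eqref{rho}, and we will show that a generic one is optimal.

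\begin{assumption}\label{ass}
Throughout this section, $\Fix(f^p)$ is totally disconnected or empty for every $p\geq1$.
\end{assumption}

This holds whenever there are only countably many periodic points. It also holds for every topologically mixing interval map.

The idea is to make $\Phi$ locally constant away from very thin layers around finitely many cuts. To locate a point within $\rho_\Phi$-distance $\lambda^{-n}$, one must give its itinerary of length $n$, and also one real number, to precision $\lambda^{-n}$, for each visit to a layer. Points making $j$ visits lie close to a slice of codimension $j$, so they should have about $e^{nh_j}$ itineraries. This leads to $e^{nh_j}\lambda^{nj}$ pieces, the count behind \eqref{main}.

\subsection{Cuts in General Position}

In the definition of $h_j$ the cuts are chosen after the times. We need a single family of cuts that works for all times at once. For $g=(g_1,\ldots,g_m)\in C(X,\R^m)$ and a finite set $E\subset\N_0\times\{1,\ldots,m\}$, put
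\[
Z_E(g)=\{x\in X: g_t(f^ix)=0\text{ for all }(i,t)\in E\}.
\]

\begin{lemma}\label{lem:generic}
For a residual set of $g\in C(X,\R^m)$ we have $h(Z_E(g))\leq h_{\#E}(f)$ for every finite $E$.
\end{lemma}

\begin{proof}
On the compact totally disconnected set $\Fix(f^p)$, every continuous function can be approximated by a locally constant one without zeros. By Tietze's theorem, for $g$ in a residual set no $g_t$ vanishes at a periodic point. For such $g$, if $x\in Z_E(g)$ and $(i,t)\neq(i',t)$ both lie in $E$, then $f^ix\neq f^{i'}x$.

Fix a countable family of closed sets containing a neighborhood base at every point. Call a tuple $K=(K_e)_{e\in E}$ from this family \emph{admissible} if $K_e\cap K_{e'}=\emptyset$ whenever $e\neq e'$ have the same second coordinate. For $g$ as above, $Z_E(g)$ is the union, over the countably many admissible $K$, of the compact sets
\[
Z_{E,K}(g)=Z_E(g)\cap\bigcap_{e=(i,t)\in E}f^{-i}K_e.
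\]
So it suffices to bound the entropy of one $Z_{E,K}(g)$. Put $j=\#E$. We may assume $j\geq1$ and $h_j<\infty$.

If $h_j\geq0$, fix rational numbers $c>h_j$ and $r,\epsilon>0$. Let $\mathcal O$ be the set of $g$ for which $Z_{E,K}(g)$ has a cover of $c$-weight less than $\epsilon$ by Bowen balls of radius $r$. If $h_j=-\infty$, let $\mathcal O$ be the set of $g$ for which $Z_{E,K}(g)$ is empty. It remains to show that $\mathcal O$ is open and dense.

If $Z_{E,K}(g)$ lies in an open set $V$, possibly empty, then $\max_{(i,t)\in E}|g_t\circ f^i|$ is bounded away from zero on the compact set $\bigcap_e f^{-i}K_e\setminus V$. Thus $Z_{E,K}(g')\subset V$ for all $g'$ near $g$, and $\mathcal O$ is open.

For density, take any $g$ and any $\eta>0$. By the definition of $h_j$, we can choose for each $e=(i,t)\in E$ a cut $B_e$ between $\{g_t\leq-\eta\}$ and $\{g_t\geq\eta\}$ so that the slice $\bigcap_ef^{-i}B_e$ has entropy less than $c$, or is empty if $h_j=-\infty$. Since $|g_t|<\eta$ on $B_e$, the continuous function
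\[
\max\big\{|g_t|-\eta,\ \min\{\eta,\dist(\cdot,B_e)\}\big\}
\]
vanishes exactly on $B_e$. (The distance to the empty set is infinite.) Give it a minus sign on the side of $B_e$ containing $\{g_t\leq-\eta\}$ and a plus sign on the other side. The result is a continuous function $\tilde g_e$ with zero set $B_e$ and $|\tilde g_e-g_t|\leq2\eta$.

By admissibility and Tietze's theorem there is $g'$, with $|g_t'-g_t|\leq2\eta$ for all $t$, such that $g_t'=\tilde g_e$ on $K_e$ for every $e=(i,t)\in E$. Then $Z_{E,K}(g')$ lies in the slice, so $g'\in\mathcal O$.
\end{proof}

\subsection{Functions with Thin Layers}

For a pseudometric $\rho$ on $X$ and $s>0$, let $\Theta_s(\rho)$ be the infimum of $\sum_Y(\diam_\rho Y)^s$ over all finite covers of $X$. If $\rho$ is a metric and $\Theta_s(\rho)=0$, then $\HD_\rho(X)\leq s$. Fix $\lambda>1$, and let $D$ denote the right-hand side of \eqref{main}.

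\begin{proposition}\label{prop:step}
Suppose $D<s<\infty$, and let $(A_t,A_t')$, $1\leq t\leq m$, be pairs of disjoint closed sets. Then there are continuous maps $u:X\to[0,1]^m$, with $u_t=0$ on $A_t$ and $u_t=1$ on $A_t'$, for which $\Theta_s(\rho_u)$ is arbitrarily small.
\end{proposition}

\begin{proof}
Take $g$ as in Lemma~\ref{lem:generic}, with $g_t<-1$ on $A_t$ and $g_t>1$ on $A_t'$. Put
\[
J=\lfloor D\rfloor,\qquad\kappa=\tfrac12(s-D)\log\lambda,\qquad c_j=(s-j)\log\lambda-\kappa.
\]
For $j\leq J$ we have $c_j=(D-j)\log\lambda+\kappa>\max\{0,h_j\}$. For $j>J$ we have $h_j=-\infty$. Hence for every $x$ the set
\[
E(x)=\{(i,t):g_t(f^ix)=0\}
\]
has at most $J$ elements.

\emph{Few signs change within a Bowen ball.} Choose an integer $L$ with $2^{J/L}\leq e^\kappa$. No $J+1$ of the functions $g_t\circ f^i$ have a common zero. By compactness there is $\theta>0$ such that, at any point, at most $J$ of those with $i<L$ have absolute value at most $\theta$. Choose $r$ so that $\dist(x,y)<r$ implies $|g(x)-g(y)|<\theta$. Apply the choice of $\theta$ at the points $y,f^Ly,f^{2L}y,\ldots$. It follows that on $B_n(y,r)$, all but at most $J\lceil n/L\rceil$ of the functions $g_t\circ f^i$ with $i<n$ have a constant nonzero sign.

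\emph{Cells.} Let $\epsilon>0$. There are countably many sets $E$ with $\#E\leq J$, and $h(Z_E(g))<c_{\#E}$ for each of them. So we can cover each $Z_E(g)$ by a family $\mathcal B_E$ of Bowen balls of radius $r$ in such a way that
\begin{equation}\label{weight}
\sum_E\ \sum_{B\in\mathcal B_E}e^{-c_{\#E}\,n(B)}<\epsilon,
\end{equation}
where $n(B)$ is the length of $B$.

For $B\in\mathcal B_E$, call $g_t\circ f^i$ \emph{ordinary} if $i<n(B)$ and $(i,t)\notin E$. Delete from $B$ the zeros of the ordinary functions, and divide the rest according to their signs. This produces at most $2^{J\lceil n(B)/L\rceil}\leq2^Je^{\kappa n(B)}$ nonempty open sets, the \emph{cells} of $(E,B)$. The cells cover $X$, because $x$ belongs to some $B\in\mathcal B_{E(x)}$, and no ordinary function of $(E(x),B)$ vanishes at $x$.

\emph{The thickness of the layers.} Define the \emph{$\tau$-core} of a cell as the subset on which all its ordinary functions have absolute value greater than $\tau$. The cores are open and increase to the cell as $\tau\to0$. By compactness, there is $\tau\in(0,1)$ such that finitely many $\tau$-cores cover $X$. Define
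\[
u_t=\min\Big\{1,\ \max\Big\{0,\ \frac{g_t+\tau}{2\tau}\Big\}\Big\}.
\]
These functions have the required values on $A_t$ and $A_t'$.

\emph{The count.} Consider one of the finitely many cores, coming from $(E,B)$, and put $n=n(B)$. On it, $u_t\circ f^i$ is constant whenever $i<n$ and $(i,t)\notin E$. Divide the core into at most $(2\lambda^n)^{\#E}$ pieces, on each of which the functions $u_t\circ f^i$ with $(i,t)\in E$ vary by at most $\lambda^{-n}$. By \eqref{rho} each piece has $\rho_u$-diameter at most $C\lambda^{-n}$, where $C^2=J+m/(1-\lambda^{-2})$. Therefore, by \eqref{weight},
\[
\Theta_s(\rho_u)\leq\sum_E\sum_{B\in\mathcal B_E}2^Je^{\kappa n(B)}\cdot2^J\lambda^{n(B)\#E}\cdot C^s\lambda^{-sn(B)}<4^JC^s\epsilon.\qedhere
\]
\end{proof}

\subsection{The Least Dimension for a Given Lipschitz Constant}

\begin{theorem}\label{th:main}
Let $f$ be a continuous map of a nonempty compact metrizable space satisfying Assumption~\ref{ass}, and let $\lambda>1$. Then
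\[
D_f(\lambda)=\sup_{j\geq0}\Big(j+\frac{h_j(f)}{\log\lambda}\Big).
\]
The infimum defining $D_f(\lambda)$ is attained by $\rho_\Phi$ for a residual set of $\Phi\in C(X,\ell^2)$.
\end{theorem}

\begin{proof}
Proposition~\ref{prop:lower} gives $D_f(\lambda)\geq D$.

Maps with only finitely many nonzero coordinates are dense in $C(X,\ell^2)$. Such a map can be made injective by placing a small embedding of $X$ in the unused coordinates. Separating all pairs of points at distance at least $1/k$ is an open condition. So the injective $\Phi$ form a residual set, and for them $\rho_\Phi$ is a metric making $f$ $\lambda$-Lipschitz. If $D=\infty$ we are done. Otherwise it suffices to prove that
\[
\mathcal U=\{\Phi:\Theta_s(\rho_\Phi)<\epsilon\}
\]
is open and dense for all rational $s>D$ and $\epsilon>0$. It is open because the $\rho_\Phi$-diameter of a set depends continuously on $\Phi$, and our covers are finite.

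For density, let $\Phi$ have finitely many nonzero coordinates, and let $\eta>0$. Let $\phi$ be one of these coordinates, with values in $[a,a+N\eta]$. To it we attach the pairs
\[
A_t=\{\phi\leq a+(t-1)\eta\},\qquad A_t'=\{\phi\geq a+t\eta\},\qquad 1\leq t\leq N.
\]
For any functions $u_t:X\to[0,1]$ equal to $0$ on $A_t$ and $1$ on $A_t'$, the sum $a+\eta\sum_tu_t$ is within $\eta$ of $\phi$. Apply Proposition~\ref{prop:step} to the pairs from all the coordinates together, and replace each coordinate by its sum. If $\eta$ is small, the resulting map $\Phi'$ is close to $\Phi$. It is an affine function of $u$ whose coefficients do not depend on the choice of $u$. Hence $\Theta_s(\rho_{\Phi'})\leq C\,\Theta_s(\rho_u)$ with $C$ independent of $u$, and a suitable $u$ gives $\Phi'\in\mathcal U$.
\end{proof}

\begin{corollary}\label{cor:manifold}
Let $f$ be a homeomorphism or a $C^1$ map of a closed smooth $d$-manifold, satisfying Assumption~\ref{ass}, and let $\lambda>1$. Then $f$ is $\lambda$-Lipschitz for some metric of Hausdorff dimension $d$ if and only if
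\[
\log\lambda\geq\max_{1\leq k\leq d}\frac{h_{d-k}(f)}{k}.
\]
\end{corollary}

\begin{proof}
By Theorem~\ref{th:main} it suffices to check that $h_d=0$ and $h_{d+1}=-\infty$. We know $h_d\geq0$. For a $C^1$ map, apply Proposition~\ref{prop:lower} to a Riemannian metric. For a homeomorphism, take all times to be zero. Choose smooth functions which are negative on $A_i$ and positive on $A_i'$, and a regular value near the origin of the resulting map to $\R^j$. Its fiber is a slice, finite if $j=d$ and empty if $j=d+1$.
\end{proof}

For the following classes the whole function $D_f$ is explicit.

\begin{corollary}\label{cor:explicit}
Under Assumption~\ref{ass}, with $h=h(f)$:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $D_f(\lambda)=\max\{1,\ h/\log\lambda\}$ for continuous interval maps;
\item $D_f(\lambda)=\max\{2,\ 1+h/\log\lambda\}$ for $C^2$ diffeomorphisms of closed surfaces;
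\item $D_f(\lambda)=\max\{2k,\ h/\log\lambda\}$ for endomorphisms of $\CP^k$ of degree $q\geq2$;
\item $D_f(\lambda)=\max\{4,\ 2+h/\log\lambda\}$ for automorphisms of compact K\"ahler surfaces.
\end{enumerate}
\end{corollary}

\begin{proof}
On the interval a cut can be chosen finite and disjoint from any given finite set. If $B$ is finite, then $f^{-n}B$ is covered by boundedly many Bowen balls of a given radius and any length, so $h_1=0$. Given times $n_1\leq n_2$, choose $B_1$ finite and $B_2$ disjoint from $f^{n_2-n_1}B_1$. The slice is empty, so $h_2=-\infty$. This proves (i).

In the other cases $h_d=0$ and $h_{d+1}=-\infty$, as in the previous proof. In (ii), Proposition~\ref{prop:pesin} gives $h_1=h$. In (iii), Corollary~\ref{cor:values} and Proposition~\ref{prop:lower} give $h_j\leq(1-\frac{j}{2k})h$. So every term of \eqref{main} is at most a convex combination of the terms $j=0$ and $j=2k$. In (iv) we have $h_2=h$, and in the same way $h_3\leq h/2$.
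\end{proof}

The assumption is automatic in (iii). In particular, every rational map of degree $q\geq2$ has Lipschitz constant exactly $\sqrt q$ for some metric of Hausdorff dimension $2$ on the sphere.

We can also decide when the inequality at the start of this paper can be made an equality.

\begin{corollary}\label{cor:equality}
Suppose Assumption~\ref{ass} holds, $0<h(f)<\infty$, and $h_j(f)=-\infty$ for some $j$. Then some metric satisfies $h(f)=\HD_\rho(X)\log\Lip_\rho(f)$ if and only if $h_1(f)<h(f)$.
\end{corollary}

\begin{proof}
By Theorem~\ref{th:main}, $D_f(\lambda)\log\lambda=\max_j(h_j+j\log\lambda)$, and $D_f(\lambda)$ is attained. Only finitely many terms matter, and the $h_j$ are nonincreasing. So the maximum equals $h_0$ for some $\lambda>1$ exactly when $h_1<h_0$.
\end{proof}

Thus equality is possible for rational maps, and by Proposition~\ref{prop:pesin} it is impossible for $C^2$ diffeomorphisms of positive entropy.

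\subsection{An Example}

In Corollary~\ref{cor:values}, finite volume and minimal dimension lead to the same infimum of Lipschitz constants. Without smoothness they need not.

\begin{example}\label{ex:gap}
Bobok and Roth \cite{BR} exhibit a mixing, countably Markov interval map with $\Lambda(f)=5$ and $\exp h(f)=2+2\sqrt2$. By Corollary~\ref{cor:explicit}(i), the interval carries a metric of Hausdorff dimension $1$ for which this map has Lipschitz constant exactly $2+2\sqrt2$. Every such metric has infinite length. The gap found in \cite{BR} therefore comes entirely from the demand for finite length.
\end{example}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:poly}]
The coefficients of $P$ lie in a subspace of dimension $N\geq d$, where $N$ depends only on $d$ and $p$. Choose orthonormal coordinates in it. For each set $I$ of $d$ coordinates, let $\pi_I:\ell^2\to\R^d$ be the orthogonal projection and $J_I=\det D(\pi_IP)$. Put
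\[
U_I=\big\{t\in\operatorname{int}Q:\ 2|J_I(t)|>\max_{I'}|J_{I'}(t)|\big\}.
\]
On this open set $\pi_IP$ is a local diffeomorphism. By Cramer's rule there is $L=L(N,d)$ such that
\begin{equation}\label{cramer}
|DP(t)v|\leq L\,|\pi_IDP(t)v|\qquad(t\in U_I,\ v\in\R^d).
\end{equation}
The sets $U_I$ cover the interior points of $Q$ at which $DP$ has rank $d$.

Let $Z$ be the union of $\partial Q$, the boundaries $\partial U_I$, and the set where $DP$ has rank less than $d$. Let $S=P(Z)$. By the Tarski--Seidenberg theorem, $S$ is semialgebraic, with complexity bounded in terms of $d$ and $p$. Its dimension is at most $d-1$: the boundaries have dimension less than $d$, and the image of the last set is $\Hm^d$-null by the area formula. A semialgebraic subset of a ball of radius $R$ in $\R^N$, of bounded complexity and dimension at most $d-1$, is covered by $C\delta^{1-d}$ balls of radius $\delta$ \cite[Chapter 5]{YC}. Enlarging these to radius $(L+2)\delta$, we cover all points $F(t)$ with $\dist(P(t),S)\leq L\delta$.

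Now suppose $\dist(P(t),S)>L\delta$. Then $t\in U_I$ for some $I$, and
\[
K=\{t'\in U_I:|P(t')-P(t)|\leq L\delta\}
\]
is compact, since its closure misses $\partial U_I$. Let $V\subset\R^d$ be the closed ball of radius $\delta$ about $\pi_IP(t)$. Lift the radii of $V$ through $\pi_IP|_{U_I}$, starting at $t$. By \eqref{cramer} the lifts stay in $K$, so each extends over the whole radius. Together they define a continuous map $\gamma:V\to K$ with $\pi_IP\gamma=\mathrm{id}$.

The map $\pi_IF\gamma$ is within $\delta/2$ of the identity on $V$. By Brouwer's theorem its image contains the concentric ball of radius $\delta/2$. Since $\pi_I$ is $1$-Lipschitz, $\Hm^d(F(\gamma V))\geq\delta^d/C$. Finally, $F(\gamma V)$ lies within distance $(L+1)\delta$ of $F(t)$.
\end{proof}

\end{document}
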